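# The Aviles–Giga energy on convex domains: decomposition, monotonicity and minimality of the distance function

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, on every bounded convex planar domain of class $C^2$, the clamped minimizers of the Aviles–Giga functional converge to the distance from the boundary. This was conjectured by Ortiz and Gioia and by Aviles and Giga. The proof bounds the energy from below by the sum of two functionals that contain no derivatives, and estimates this sum through a monotonicity formula. As applications, we compute the limiting minimal energy and show that the line energies with exponent $1\le p\le 3$ are lower semicontinuous and, on convex domains, are minimized by the distance function.

## 1. Introduction

The Aviles–Giga functional
$$F_\varepsilon(v;\Omega)=\int_\Omega \Big(\varepsilon|\nabla^2v|^2+\frac1\varepsilon\big(1-|\nabla v|^2\big)^2\Big)dx,\qquad \Omega\subset\mathbb R^2,$$
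describes a competition between bending and a preferred slope. It arises in models of smectic liquid crystals [AG1] and of blisters in thin films [OG]. As $\varepsilon\to0$, fields of bounded energy approach solutions of the eikonal equation $|\nabla u|=1$ [ADM, DKMO]. A fold of $u$, that is, a jump of its gradient, is charged according to the line energy
$$E(u)=\frac13\int_{J_{\nabla u}}|[\nabla u]|^3\,d\mathcal H^1 .$$

The eikonal equation has infinitely many Lipschitz solutions vanishing on $\partial\Omega$, and one wants to know which of them is selected by minimization. Ortiz and Gioia [OG], and more explicitly Aviles and Giga [AG2], conjectured that on a convex domain the clamped minimizers converge to $\operatorname{dist}(\cdot,\partial\Omega)$; see [Ma, Section 1.1].

Previous results concern special domains. Jin and Kohn [JK] found the limiting minimal energy of an ellipse. The disc was treated in [JOP], and [Lo] gives a quantitative version for domains close to a disc. Ignat and Merlet [IM] proved minimality of the distance function for line energies on some further shapes, and showed that it can fail without convexity. The closest result to ours is due to Marconi [Ma], who proved convergence of the minimizers on ellipses and stadiums. On these domains a single Jin–Kohn entropy gives the sharp lower bound, because the distance function folds along one straight segment. Selection results for other energies are in [AG2], for the total variation of the Hessian, and in [ALR], for a micromagnetic model.

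Here we prove the conjecture on all convex $C^2$ domains. The underlying lower bound holds on every bounded convex domain and assumes no regularity of the limit.

Our plan resembles that in the work of Barroso, Matias, Morandotti and Owen on second-order structured deformations [BMMO]. They replace an energy involving second gradients and gradient jumps by a sum of two functionals of lower order. They then localize these and identify their bulk and interfacial parts by the blow-up method [FM]. Their splitting uses Alberti's theorem and creates jumps of the deformation, which are not allowed in our problem. We split instead by means of the forward and backward Hopf–Lax operators. One of the resulting functionals measures the ridges of $u$, and the other its valleys. The new ingredient is a monotonicity formula that connects small scales, where these functionals see the energy, with large scales, where they see the boundary data. Its proof uses the double envelope of Lasry and Lions [LL] and Minty's parametrization [Mi].

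Section 2 collects notation and known results, and Section 3 contains the main theorems. In Section 4 we introduce the two functionals and prove the monotonicity formula. In Section 5 we compare them with $F_\varepsilon$ and prove the main theorems. Section 6 gives an explicit formula for the minimal energy and treats other line energies.

## 2. Preliminaries

### 2.1. Notation

- $B_r(x)$ is the open disc of centre $x$ and radius $r$, and $B_r=B_r(0)$.
- $a_+=\max\{a,0\}$ and $a_-=\max\{-a,0\}$.
- An *eikonal solution* is a locally Lipschitz function $u$ with $|\nabla u|=1$ a.e.
- A *cone* is a function $c\pm|x-x_0|$.
- $[\nabla u]=\nabla u^+-\nabla u^-$ is the difference of the traces on the jump set.
- $C$ is a constant that may vary between occurrences. Integrals without a domain are over $\mathbb R^2$.

### 2.2. Eikonal solutions of finite entropy

An *entropy* is a smooth map $\Phi:S^1\to\mathbb R^2$ such that $\frac{d}{ds}\Phi(e^{is})$ is parallel to $e^{is}$. An eikonal solution $u$ in an open set $U$ has *finite entropy* if every production $\operatorname{div}\Phi(\nabla u)$ is a locally finite measure. We denote by $\nu$ the least upper bound of the measures $|\operatorname{div}\Phi(\nabla u)|$ with $\|\Phi\|_{C^2}\le1$. Several of the references below are written for the rotated field $\nabla^\perp u$.

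**Theorem 2.1** ([ADM, DKMO]; see also [DLO]).

(i) *If $\varepsilon_k\to0$, $\sup_kF_{\varepsilon_k}(v_k;U)<\infty$ and $v_k\to u$ in $L^1_{\rm loc}$, then $u$ is an eikonal solution of finite entropy. If the energies tend to zero, then $\nu=0$.*

(ii) *If $u_k$ are eikonal solutions and the measures $\nu_k$ are locally uniformly bounded, then $\{\nabla u_k\}$ is precompact in $L^1_{\rm loc}$.*

**Theorem 2.2** ([GL, Theorem 2.6], [DLO]). *Let $u$ have finite entropy in $U$.*

(i) *The measure $\nu$ is locally finite. For compact $K\subset U$ and small $h$,*
$$\int_K|\nabla u(x+h)-\nabla u(x)|^3dx\le C_K|h|.$$

(ii) *There is a countably $\mathcal H^1$-rectifiable set $J$ on which $\nabla u$ has strong one-sided traces $\mathcal H^1$-a.e. On $J$, each production equals the jump of the normal component of $\Phi(\nabla u)$ times $\mathcal H^1$. The productions vanish on subsets of $U\setminus J$ of finite $\mathcal H^1$ measure.*

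In particular $\nu\llcorner J=\theta\,\mathcal H^1\llcorner J$. The Jin–Kohn entropies show that $\theta>0$ wherever the traces differ. We discard from $J$ the points where they agree, and an $\mathcal H^1$-null set. By the density theorems in [AFP, Chapter 2], we may then assume that at every $x_0\in J$, in suitable orthonormal coordinates and as $t\to0$,
$$\frac{u(x_0+t\xi)-u(x_0)}t\to c\,\xi_1\pm a|\xi_2|,\qquad \frac{\nu(x_0+t\,\cdot)}{t}\overset{*}{\rightharpoonup}\theta(x_0)\,\mathcal H^1\llcorner\{\xi_2=0\}. \tag{2.1}$$
The first convergence is locally uniform, $a=\frac12|[\nabla u](x_0)|$, and $a^2+c^2=1$. The set where $\nu$ has positive upper density is $\sigma$-finite for $\mathcal H^1$, so
$$\nu(B_r(x_0))=o(r)\quad\text{for $\nu$-a.e. }x_0\notin J. \tag{2.2}$$
We define $E(u)$ by integration over $J$. When $\nabla u\in BV$, this is the usual definition.

**Theorem 2.3** ([JOP]). *An eikonal solution in a disc with $\nu=0$ is either of class $C^1$ or a cone. An eikonal solution in $\mathbb R^2$ with $\nu=0$ is either affine or a cone.*

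**Theorem 2.4.**

(i) ([JK, AG3, ADM], with Theorem 2.2.) *In Theorem 2.1(i), suppose that the energy densities converge weakly\* to a measure $\mu$. Then $\mu\ge\frac13|[\nabla u]|^3\mathcal H^1\llcorner J$. Moreover, $E$ is lower semicontinuous under locally uniform convergence of eikonal solutions with $BV_{\rm loc}$ gradient.*

(ii) ([Po]; see also [CDL].) *Let $U$ be a bounded $C^2$ domain and $u$ an eikonal solution with $\nabla u\in BV(U)$. There are $v_\varepsilon\in W^{2,2}(U)$ with $v_\varepsilon\to u$ in $W^{1,1}$ and $F_\varepsilon(v_\varepsilon;U)\to E(u)$. If $u=0$ and $\partial_nu=-1$ on $\partial U$, the $v_\varepsilon$ can be chosen with the same boundary conditions.*

### 2.3. Hopf–Lax operators

For a $1$-Lipschitz function $w$ on $\mathbb R^2$ and $t>0$, set
$$S_t^+w(x)=\max_y\Big\{w(y)-\frac{|x-y|^2}{2t}-\frac t2\Big\},\qquad S^-_tw=-S_t^+(-w),\qquad S_0^\pm w=w.$$
We use the following standard properties; see [Ev, Section 3.3].

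**(S1)** $S^\pm_t$ are order-preserving semigroups on $1$-Lipschitz functions, and they commute with the addition of constants. The extrema are attained in $\overline B_t(x)$.

**(S2)** We have $w-\frac t2\le S^+_tw\le w\le S_t^-w\le w+\frac t2$ and $S_t^+S_t^-w\le w\le S_t^-S_t^+w$. Hence $S_t^+S_t^-S_t^+=S_t^+$.

**(S3)** $S_t^+w+\frac{|x|^2}{2t}$ is convex and $S_t^-w-\frac{|x|^2}{2t}$ is concave.

**(S4)** Where $w$ is differentiable, $\pm(w-S_h^\pm w)/h\to\frac12(1-|\nabla w|^2)$ as $h\to0$.

**(S5)** $S_t^-w$ is the only Lipschitz function $W(x,t)$ such that $W(\cdot,0)=w$, $\partial_tW=\frac12(1-|\nabla W|^2)$ a.e., and $W(\cdot,t)-\frac{|x|^2}{2t}$ is concave for every $t>0$.

## 3. Statement of the problem and main result

From now on, $\Omega\subset\mathbb R^2$ is a nonempty bounded open convex set. Its signed distance function is
$$d(x)=\operatorname{dist}(x,\mathbb R^2\setminus\Omega)-\operatorname{dist}(x,\Omega).$$
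This is a concave eikonal solution, of class $C^{1,1}_{\rm loc}$ outside $\overline\Omega$. Thus $\nabla d\in BV_{\rm loc}$ and $E(d)<\infty$. When $\partial\Omega$ is of class $C^2$, with outer normal $n$, the clamped class is
$$\mathcal A=\{v\in W^{2,2}(\Omega):\ v=0\text{ and }\partial_nv=-1\text{ on }\partial\Omega\}.$$

**Theorem 3.1.** *Let $\partial\Omega$ be of class $C^2$. Then*
$$\lim_{\varepsilon\to0}\ \inf_{\mathcal A}F_\varepsilon(\cdot\,;\Omega)=E(d).$$
*If $v_\varepsilon\in\mathcal A$ and $F_\varepsilon(v_\varepsilon;\Omega)-\inf_{\mathcal A}F_\varepsilon(\cdot\,;\Omega)\to0$, then $v_\varepsilon\to\operatorname{dist}(\cdot,\partial\Omega)$ uniformly and in $W^{1,4}(\Omega)$.*

We deduce this from the following lower bound, which needs no smoothness of $\partial\Omega$.

**Theorem 3.2.** *Let $U\supset\overline\Omega$ be bounded and open, and let $\varepsilon_k\to0$. Suppose that $v_k\in W^{2,2}(U)$ converge in $L^1(U)$ to a function $u$ with $u=d$ in $U\setminus\Omega$. Then*
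$$\liminf_{k\to\infty}F_{\varepsilon_k}(v_k;U)\ge E(d),$$
*and the inequality is strict unless $u=d$.*

**Remark 3.3.** The limit $u$ is not assumed to have a $BV$ gradient. Since the energy is computed in a neighbourhood of $\overline\Omega$, boundary layers are included.

## 4. Preliminary results

### 4.1. Decomposition

In this subsection and the next, $u$ is any $1$-Lipschitz function on $\mathbb R^2$ that equals $d$ outside $\Omega$. Then $u\le d$. From every point there starts a half-line along which $d$ decreases at unit rate, and therefore $S_t^-d=d$. Put
$$u_t=S_t^+u,\qquad \hat u_t=S_t^-u_t .$$
By (S1) and (S2),
$$u_t\le u\le\hat u_t\le S_t^-u\le d,\qquad u_t=d\ \text{ on }\{d\le-t\}. \tag{4.1}$$
For the last identity, move a distance $t$ towards the nearest point of $\overline\Omega$.

Our substitute for the energy is the sum of a ridge term and a valley term:
$$I_t(u)=\frac8{t^2}\int(u-S_t^+u)\,dx+\frac8{t^2}\int(S_t^-u-u)\,dx .$$
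By (4.1),
$$I_t(u)\ge M_u(t):=\frac{8}{t^2}\,Y(t)-\frac{2\pi t}3,\qquad\text{where}\quad Y(t):=\int(\hat u_t-u_t)\,dx. \tag{4.2}$$

### 4.2. Monotonicity

**Lemma 4.1.** *For every $t>0$,*
$$\frac12\int(1-|\nabla u_t|^2)\,dx+\frac12\int(1-|\nabla\hat u_t|^2)\,dx=\frac{2Y(t)}t+\frac{\pi t^2}{12}.$$

*Proof.* For $0\le s\le t$ let
$$w_s=S_s^-u_t,\qquad b(s)=\frac12\int(1-|\nabla w_s|^2)\,dx.$$
By (4.1), $w_s=d$ on $\{d\le-t\}$. By (S1) and (S4), $Y(t)=\int_0^tb(s)\,ds$. We show that $b$ is a quadratic polynomial with leading coefficient $\pi/4$.

The function $\psi=\frac12|x|^2+tu_t$ is convex. By Minty's theorem, each $z\in\mathbb R^2$ can be written uniquely as $z=(x+y)/2$ with $y\in\partial\psi(x)$. Set $p(z)=(y-x)/t$. This is a subgradient of the semiconvex function $u_t$ at $x$, so $|p|\le1$. Monotonicity of $\partial\psi$ shows that $p$ is $(2/t)$-Lipschitz. For $0\le s\le t$, the map
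$$X_s(z)=x+sp(z)=z+(s-t/2)\,p(z)$$
is therefore Lipschitz, with nonnegative Jacobian. It is onto, being a bounded continuous perturbation of the identity.

Suppose that $w_s$ is differentiable at $\zeta=X_s(z)$. We claim that $\nabla w_s(\zeta)=p(z)$. This is clear for $s=0$. For $s>0$, the function $u_t+|\cdot-\zeta|^2/(2s)$ is convex and has zero as a subgradient at $x$. Thus $x$ attains the minimum that defines $w_s(\zeta)$, and $\nabla w_s(\zeta)=(\zeta-x)/s=p(z)$.

In particular, almost every $\zeta$ has exactly one preimage under $X_s$. The area formula gives
$$b(s)=\frac12\int(1-|p|^2)\det\big(\mathrm{Id}+(s-t/2)\nabla p\big)\,dz .$$
This is a quadratic polynomial in $s$. On large circles $p=\nabla d$ takes values in $S^1$ and has degree one. By the degree formula, the leading coefficient is
$$\frac12\int(1-|p|^2)\det\nabla p\,dz=\frac12\int_{B_1}(1-|q|^2)\,dq=\frac\pi4 .$$
Consequently $\int_0^tb\,ds=\frac t2\big(b(0)+b(t)\big)-\frac{\pi t^3}{24}$, which is the assertion. ∎

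**Theorem 4.2.** *The function $M_u$ is nonincreasing. The function $M_d$ is a constant $m$, and $I_t(d)=m+2\pi t/3$. Moreover,*
$$\liminf_{t\to0}I_t(u)\ge m,$$
*with strict inequality unless $u=d$.*

*Proof.* By (S1) and (S2), $u_t(x)$ and $\hat u_t(x)$ are Lipschitz in $(x,t)$, and
$$\hat u_{t+h}=S_h^-S_t^-S_h^+u_t\le S_h^-\hat u_t .$$
Thus (S4) gives, almost everywhere,
$$-\partial_tu_t=\tfrac12(1-|\nabla u_t|^2),\qquad \partial_t\hat u_t\le\tfrac12(1-|\nabla\hat u_t|^2).$$
We differentiate (4.2) and use Lemma 4.1. For a.e. $t$,
$$M_u'(t)=-\frac8{t^2}\int\Big(\frac{1-|\nabla\hat u_t|^2}2-\partial_t\hat u_t\Big)dx\le0. \tag{4.3}$$
Since $M_u$ is locally Lipschitz, it is nonincreasing. For $u=d$, (4.1) gives $\hat u_t=d$, so the integrand vanishes. This proves the statements about $d$.

Next, $u_t\le S_t^+d$ and $\hat u_t\ge u$. Hence
$$M_u(t)-m\ge-\frac8{t^2}\int_\Omega(d-u)\,dx .$$
Letting $t\to\infty$ and using monotonicity, we find $M_u(t)\ge m$ for all $t$. The inequality now follows from (4.2).

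Suppose that equality holds. Then $M_u\equiv m$, and the integrand in (4.3) vanishes a.e. By (S3) and (S5),
$$\hat u_t=S_t^-u\qquad\text{for all }t>0 .$$
Fix $t>2(\max d-\min_{\overline\Omega}u)$. For all $x$ and $y$,
$$u(y)+\frac{|x-y|^2}{2t}+\frac t2\ge d(x).$$
For $y\in\Omega$ this follows from the choice of $t$. For $y\notin\Omega$, the left side is at least $d(y)+|x-y|$. Thus $\hat u_t=S_t^-u=d$, and (S2) yields $S_t^+u=S_t^+d$.

Finally, fix $y$, take a supergradient $q$ of $d$ at $y$, and put $x=y-tq$. By strict concavity, $y$ is the only maximizer in the definition of $S_t^+d(x)$. Since $u\le d$ and $S_t^+u(x)=S_t^+d(x)$, a maximizer for $u$ is also a maximizer for $d$, and the two functions agree there. Hence $u(y)=d(y)$. ∎

### 4.3. Localization of the energy

The next lemma finds energy near a point where the slope is too small. If the point is a local maximum, the energy is found at a scale no smaller than the radius on which it is a maximum.

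**Lemma 4.3.** *For every $\delta\in(0,\frac12)$ there is $c_\delta\in(0,1)$ with the following property. Let $0<\varepsilon\le t$, let $v$ be smooth on $\overline B_{2t}(y)$, and let $0\le h\le t$. Assume that*
$$|\nabla v(y)|\le1-\delta,\qquad v\le v(y)\ \text{ on }\overline B_h(y),\qquad \max_{\overline B_t(y)}v\ge v(y)+\frac t2 .$$
*Then there is $\rho>0$ with $h\le\rho\le2t$ and $F_\varepsilon(v;B_\rho(y))\ge c_\delta\,\rho$.*

*Proof.* Take $y=0$ and $v(0)=0$, and put $H(r)=\max_{\overline B_r}v$. We first show that there is an absolute constant $c_1>0$ such that
$$r\ge\varepsilon,\quad F_\varepsilon(v;B_{2r})\le c_1r,\quad H(r)\ge r/2\qquad\Longrightarrow\qquad H(r/2)\ge r/4 . \tag{4.4}$$
Otherwise, rescaling gives $\varepsilon_k\le1$ and functions $v_k$ with
$$F_{\varepsilon_k}(v_k;B_2)\to0,\qquad H_k(1)\ge\tfrac12,\qquad H_k(\tfrac12)<\tfrac14.$$
They are bounded in $W^{1,4}(B_2)$, so a subsequence converges uniformly. We may also assume that $\varepsilon_k$ converges. If its limit is positive, the limit function is affine with unit slope. If $\varepsilon_k\to0$, Theorems 2.1 and 2.3 show that the limit function is a $C^1$ eikonal solution or a cone.

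A $C^1$ eikonal solution increases at unit rate along straight gradient lines. So in all cases the limit satisfies $H(r)=\min\{r,\beta\}$ for $r\le1$, for some $\beta\in[0,\infty]$. This is incompatible with $H(1)\ge\frac12$ and $H(\frac12)\le\frac14$, and (4.4) follows.

Suppose now that $F_\varepsilon(v;B_\rho)<c\rho$ for all positive $\rho\in[h,2t]$, where $c\le c_1/2$.

If $h\ge\varepsilon$, apply (4.4) with $r=t,t/2,\dots$ for as long as $r\ge h$. We obtain a radius $r<h$ with $H(r)>0$, a contradiction.

If $h<\varepsilon$, let $q_\rho$ be the mean of $\nabla v$ on $B_\rho$. For positive $\rho\in[h,\varepsilon]$,
$$\int_{B_\rho}|\nabla^2v|^2dx\le \frac{c\rho}\varepsilon,\qquad \int_{B_\varepsilon}(1-|\nabla v|)^2dx\le c\,\varepsilon^2 .$$
Poincaré's inequality, summed over dyadic radii, gives $|q_\rho|\ge1-C\sqrt c$ for these $\rho$. When $h=0$, this contradicts $|\nabla v(0)|\le1-\delta$ if $c$ is small in terms of $\delta$. When $h>0$, the embedding $W^{2,2}\subset C^0$ gives $|v(x)-q_h\cdot x|\le C\sqrt c\,h$ on $B_h$. For small $c$, this contradicts $v\le0$ on $B_h$. ∎

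## 5. Proof of the main result

The main task of this section is to compare $I_t$ with the original energy.

**Theorem 5.1.** *In the setting of Theorem 3.2, assume that the lower limit is finite, and extend $u$ by $d$ to $\mathbb R^2$. Then*
$$\limsup_{t\to0}I_t(u)\le\liminf_{k\to\infty}F_{\varepsilon_k}(v_k;U).$$

We pass to a subsequence realizing the lower limit, shrink $U$ slightly, and mollify. We may then assume that the $v_k$ are smooth and that their energy densities converge weakly\* to a finite measure $\mu$ on $U$. The gradients are bounded in $L^4$, so $v_k\to u$ locally uniformly. By Theorems 2.1 and 2.2, $u$ is a $1$-Lipschitz eikonal solution on $\mathbb R^2$, and $\nu$ is a finite measure supported in $\overline\Omega$. It suffices to bound the upper limit by $\mu(U)$.

Write $I_t(u)=\int z_t\,dx$, where
$$z_t=\frac8{t^2}\,(S_t^-u-S_t^+u),\qquad 0\le z_t\le\frac8t .$$
The function $z_t$ vanishes on $\{d\le-t\}$.

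Fix $\eta\in(0,\frac18)$ and $\Lambda\ge4$. Consider the squares $Q$ of a grid of side $t$ that meet $\{d>-t\}$, and denote their centres by $x_Q$. We call $Q$

- *heavy* if $\nu(B_{\Lambda t}(x_Q))\ge t/\Lambda$;
- *flat* if $|u-\ell|\le\eta t$ on $\overline B_{3t}(x_Q)$ for some affine $\ell$ with $|\nabla\ell|=1$.

Let $H_t$ be the union of the heavy squares, $G_t$ the union of the flat squares that are not heavy, and $V_t$ the union of the remaining squares.

### 5.1. The interfacial term

The following proposition does not involve the sequence $v_k$. It applies to every eikonal solution of finite entropy that equals $d$ outside $\Omega$, and in particular to $d$.

**Proposition 5.2.** $\displaystyle\ \limsup_{t\to0}\int_{H_t}z_t\,dx\le E(u)\le\liminf_{t\to0}I_t(u).$

*Proof.* Let $r=2\Lambda t$. For a Borel set $X$ define
$$g_t^X(x_0)=\int_{X\cap B_r(x_0)}\frac{z_t(x)}{\nu(B_r(x))}\,dx,$$
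where the integrand is zero if the denominator vanishes. On $H_t$ the denominator is at least $t/\Lambda$. By Fubini's theorem,
$$\int_{H_t}z_t\,dx=\int g_t^{H_t}d\nu,\qquad I_t(u)\ge\int g_t^{\mathbb R^2}d\nu .$$
Also $g_t^{H_t}\le C\Lambda^3$. By (2.2), for $\nu$-a.e. $x_0\notin J$ we have $g_t^{H_t}(x_0)=0$ for all small $t$.

Let $x_0\in J$, and let $R(\xi)=c\,\xi_1\pm a|\xi_2|$ be the limit in (2.1). Direct maximization gives
$$S_1^-R-S_1^+R=\tfrac12(a-|\xi_2|)_+^2.$$
Hence, for $\xi\in B_{2\Lambda}$,
$$t\,z_t(x_0+t\xi)\to4(a-|\xi_2|)_+^2,\qquad \frac{\nu(B_r(x_0+t\xi))}t\to2\theta(x_0)\sqrt{4\Lambda^2-\xi_2^2}.$$
The integral over $B_{2\Lambda}$ of the quotient of these limits is
$$\frac1{\theta(x_0)}\int_{\mathbb R}4(a-|s|)_+^2\,ds=\frac{|[\nabla u](x_0)|^3}{3\,\theta(x_0)} .$$
By Fatou's lemma, this number is at most $\liminf g_t^{\mathbb R^2}(x_0)$. On $H_t$ the quotient is bounded by $8\Lambda$, so the same number is at least $\limsup g_t^{H_t}(x_0)$. We conclude by integrating with respect to $\nu$, using Fatou's lemma for $g_t^{\mathbb R^2}$ and its reverse form for the bounded functions $g_t^{H_t}$. ∎

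### 5.2. The vortex term

**Proposition 5.3.** *For fixed $\eta$,* $\displaystyle\ \lim_{\Lambda\to\infty}\ \limsup_{t\to0}\int_{V_t}z_t\,dx=0$.

*Proof.* Put $R=18/\eta$. If $|x-x_0|\ge R$, a cone with vertex $x_0$ differs from its tangent plane at $x$ by at most $\eta/2$ on $\overline B_3(x)$.

Fix $L\ge2R$. We claim that, for $\Lambda$ large in terms of $L$ and $\eta$, every square $Q$ of $V_t$ has the following two properties, where $c_0>0$ is an absolute constant.

(a) The mean of $|\nabla u(x)-\nabla u(y)|^3$ over $x,y\in B_{Lt}(x_Q)$ is at least $c_0$.

(b) Every square with centre in $B_{2Lt}(x_Q)\setminus B_{2Rt}(x_Q)$ is flat.

To see this, take a sequence of counterexamples with $\Lambda\to\infty$. Rescale them so that $t=1$, $x_Q=0$ and $u(0)=0$. By Theorem 2.1(ii), a subsequence converges, locally uniformly and in $W^{1,3}_{\rm loc}$, to an entire eikonal solution with no entropy production. The limit is not affine, because $Q$ is not flat. By Theorem 2.3 it is a cone, and for the same reason its vertex lies in $B_R\subset B_{L/2}$. Such a cone satisfies (a) with $2c_0$, for a suitable absolute $c_0$, and it satisfies (b) with $\eta/2$. This contradiction proves the claim.

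Choose a maximal $2Lt$-separated set of centres of squares of $V_t$, and let $N$ be its cardinality. The discs of radius $Lt$ around these points are disjoint. By (a) and Theorem 2.2(i), for small $t$,
$$c_0N(\pi L^2t^2)^2\le C(Lt)^3,$$
where $C$ depends only on $u$. By (b), the set $V_t$ consists of at most $CR^2N\le CR^2/(Lt)$ squares. Each contributes at most $8t$ to the integral. Hence $\limsup_{t\to0}\int_{V_t}z_t\,dx\le CR^2/L$, and $L$ is arbitrary. ∎

### 5.3. The bulk term

Let $G_t'$ be the closed $t$-neighbourhood of $G_t$.

**Proposition 5.4.** *For every $\delta\in(0,\frac12)$ and all small $t$,*
$$\int_{G_t}z_t\,dx\le\frac{\mu(G_t')}{(1-\delta)^2}+C_\delta\sqrt\eta\,\mu(U),$$
*where $C_\delta$ depends only on $\delta$.*

*Proof.* Put $Q^*=\overline B_{4t}(x_Q)$. These discs have bounded overlap, and they lie in $U$ for small $t$. We keep $t$ fixed.

*Step 1: reduction to squares of small energy.* On a flat square, $S_t^+u\ge\ell-\eta t$ and $S_t^-u\le\ell+\eta t$. Thus $\int_Qz_t\,dx\le16\eta t$. The squares of $G_t$ with $\mu(Q^*)\ge\sqrt\eta\,t$ therefore contribute at most $C\sqrt\eta\,\mu(U)$ in total.

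Let $G$ be the union of the other squares of $G_t$. For large $k$, the function $v=v_k$ and the number $\varepsilon=\varepsilon_k\le t$ satisfy, for each of these squares,
$$F_\varepsilon(v;Q^*)<\sqrt\eta\,t,\qquad |v-\ell|\le2\eta t\ \text{ on }\overline B_{3t}(x_Q). \tag{5.1}$$

For a continuous function $w$ define
$$D_sw(x)=\max_{\overline B_s(x)}w,\qquad P[w]=w+t-D_tw .$$
Since $S_t^+u\ge D_tu-t$, we have
$$z_t\le\frac8{t^2}\big(P[u]+P[-u]\big). \tag{5.2}$$
Moreover, $P[\pm v_k]\to P[\pm u]$ uniformly on $G$.

The function $s\mapsto D_sv(x)$ is Lipschitz, and
$$P[v](x)=\int_0^t\big(1-\partial_sD_sv(x)\big)\,ds .$$
Let $y$ maximize $v$ on $\overline B_s(x)$. Moving from $y$ in the direction of the gradient shows that, wherever the derivative exists,
$$1-\partial_sD_sv(x)\le(1-|\nabla v(y)|)_+\le1. \tag{5.3}$$
Fix $s\in(0,t)$. Let $A_s$ be the set of $x\in G$ for which some such maximizer satisfies $|\nabla v(y)|<1-\delta$.

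*Step 2: the set $A_s$ is small.* Fix a square $Q$ of $G$ and put $e=\nabla\ell$. Let $x\in A_s\cap Q$, with a maximizer $y$ as in the definition of $A_s$. From $v(y)\ge v(x+se)$ and (5.1) we get $e\cdot(y-x)\ge s-4\eta t$. As $|y-x|\le s$, it follows that
$$|y-x-se|\le3\sqrt\eta\,t. \tag{5.4}$$

By (5.1), we also have $v(y+te)\ge v(y)+t/2$. Lemma 4.3 therefore applies with $h=s-|x-y|$. It provides a disc $B_\rho(y)\subset Q^*$ with
$$\rho\ge s-|x-y|,\qquad F_\varepsilon(v;B_\rho(y))\ge c_\delta\,\rho .$$
Vitali's lemma selects disjoint discs $B_{\rho_i}(y_i)$ from this family, such that every $B_\rho(y)$ meets one of them with $\rho\le2\rho_i$. By (5.1),
$$\sum_i\rho_i\le\frac{F_\varepsilon(v;Q^*)}{c_\delta}\le\frac{\sqrt\eta\,t}{c_\delta}.$$
If the disc of $x$ is assigned to the index $i$, then $|y-y_i|\le3\rho_i$. Together with (5.4), this gives
$$s-5\rho_i\le|x-y_i|\le s+3\rho_i,\qquad |x-y_i+se|\le3\sqrt\eta\,t+3\rho_i .$$
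These conditions describe the intersection of an annulus with a disc. Its area is at most $C\rho_i(\sqrt\eta\,t+\rho_i)$. Summing over $i$ and then over $Q$, we obtain
$$|A_s|\le C_\delta\sqrt\eta\;t\sum_QF_\varepsilon(v;Q^*). \tag{5.5}$$

*Step 3: the complement of $A_s$.* Where $\nabla v\ne0$, set
$$n=\frac{\nabla v}{|\nabla v|},\qquad v_{\tau\tau}=\nabla^2v[n^\perp,n^\perp].$$
If $x\in G\setminus A_s$, every maximizer $y$ lies on $\partial B_s(x)$ and satisfies
$$|\nabla v(y)|\ge1-\delta,\qquad x=y-s\,n(y),\qquad v_{\tau\tau}(y)\le\frac{|\nabla v(y)|}s .$$
Since $\det\nabla n=0$, the map $y\mapsto y-s\,n(y)$ has Jacobian $1-s\,v_{\tau\tau}/|\nabla v|$. This is nonnegative at the maximizers. We also have
$$\frac{(1-|\nabla v|)_+}{|\nabla v|}\le\frac{\big|1-|\nabla v|^2\big|}{2(1-\delta)^2}\qquad\text{where }|\nabla v|\ge1-\delta .$$
By (5.3) and the area formula,
$$\int_{G\setminus A_s}(1-\partial_sD_sv)\,dx\le\int_{G'_t}(1-|\nabla v|)_+\,dy+\frac{s}{2(1-\delta)^2}\int_{G_t'\cap\{\nabla v\neq0\}}\big|1-|\nabla v|^2\big|\,(v_{\tau\tau})_-\,dy .$$
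The first integral on the right is $O(\sqrt{\varepsilon})$.

*Step 4: conclusion.* We add (5.5) and integrate over $s\in(0,t)$. As $k\to\infty$,
$$\frac8{t^2}\int_GP[v]\,dx\le\frac2{(1-\delta)^2}\int_{G_t'\cap\{\nabla v\neq0\}}\big|1-|\nabla v|^2\big|\,(v_{\tau\tau})_-\,dy+C_\delta\sqrt\eta\,\mu(U)+o(1).$$
The same estimate holds for $-v$, with $(v_{\tau\tau})_+$ in place of $(v_{\tau\tau})_-$. We add the two estimates and use
$$2\big|1-|\nabla v|^2\big|\,|v_{\tau\tau}|\le\varepsilon|\nabla^2v|^2+\frac1\varepsilon(1-|\nabla v|^2)^2 .$$
Since $G_t'$ is compact, $\limsup_kF_{\varepsilon_k}(v_k;G_t')\le\mu(G_t')$. The proposition follows from (5.2) and Step 1. ∎

### 5.4. Conclusion

*Proof of Theorem 5.1.* Let $J_\Lambda=\{x\in J:\theta(x)>\Lambda^{-2}\}$. If $x_0\in J_\Lambda$ and $t$ is small, then $\nu(B_{\Lambda t/2}(x_0))>t/\Lambda$ by (2.1). Every square with centre within $2t$ of $x_0$ is then heavy, so $x_0\notin G_t'$. Hence
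$$\limsup_{t\to0}\mu(G_t')\le\mu(U\setminus J_\Lambda).$$
We add the estimates of Propositions 5.2, 5.3 and 5.4, let $t\to0$, and then let $\Lambda\to\infty$. This gives
$$\limsup_{t\to0}I_t(u)\le E(u)+\frac{\mu(U\setminus J)}{(1-\delta)^2}+C_\delta\sqrt\eta\,\mu(U).$$
By Theorem 2.4(i), $E(u)\le\mu(J)$. We finish by letting $\eta\to0$ and then $\delta\to0$. ∎

*Proof of Theorem 3.2.* We may assume that the lower limit is finite. Proposition 5.2, applied to $d$, gives $E(d)\le m$, where $m$ is the constant of Theorem 4.2. By Theorems 4.2 and 5.1,
$$E(d)\le m\le\liminf_{t\to0}I_t(u)\le\liminf_{k\to\infty}F_{\varepsilon_k}(v_k;U). \tag{5.6}$$
The middle inequality is strict unless $u=d$. ∎

*Proof of Theorem 3.1.* Theorem 2.4(ii) gives $\limsup_{\varepsilon\to0}\inf_{\mathcal A}F_\varepsilon\le E(d)$.

Let $v_\varepsilon$ be as in the statement, and extend it by $d$ to $U=\{d>-1\}$. The extension belongs to $W^{2,2}(U)$, and the added energy is $O(\varepsilon)$. These functions are bounded in $W^{1,4}(U)$. Thus every sequence $\varepsilon_k\to0$ has a subsequence along which they converge uniformly. By Theorem 3.2 and the upper bound, the limit is $d$ and the energies converge to $E(d)$.

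Finally, $\nabla v_\varepsilon\rightharpoonup\nabla d$ in $L^4$, while $|\nabla v_\varepsilon|\to1=|\nabla d|$ in $L^4$. Hence the gradients converge strongly. ∎

## 6. Example and applications

### 6.1. An example

The minimal energy can be computed without locating the folds of $d$. Set $d^*(q)=\max_x\,(d(x)-q\cdot x)$ for $|q|<1$. Then
$$E(d)=4\operatorname{Per}(\Omega)-8\int_{B_1}d^*(q)\,dq. \tag{6.1}$$

To verify this, apply (5.6) to a sequence given by Theorem 2.4(ii) for $d$ in a large disc. This shows that $E(d)=m$. The cone $\kappa(x)=-|x|$ satisfies $\int(\kappa-S_t^+\kappa)\,dx=\pi t^3/12$. Therefore, for every $t$,
$$m=8\int\big[(d-\kappa)-(S_t^+d-S_t^+\kappa)\big](-tq)\,dq .$$
As $t\to\infty$, the integrand stays bounded, and it vanishes for $|q|\ge1+C/t$. For $0<|q|<1$ it converges to $h_\Omega(-q/|q|)-d^*(q)$, where $h_\Omega$ is the support function of $\Omega$. Cauchy's formula $\int_{S^1}h_\Omega=\operatorname{Per}(\Omega)$ now gives (6.1).

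For the square $(-1,1)^2$ we have $d^*(q)=\max\{1,|q_1|+|q_2|\}$, and (6.1) gives $32-\frac{80}3=\frac{16}3$. This agrees with the energy of a jump of size $\sqrt2$ along the two diagonals.

### 6.2. Applications

Consider the line energies
$$E_p(u)=\int_{J_{\nabla u}}|[\nabla u]|^p\,d\mathcal H^1$$
on eikonal solutions with $BV_{\rm loc}$ gradient. Their lower semicontinuity for $1\le p\le3$ was conjectured in [ADM]. It is known for $p=3$ [AG3, ADM] and $p=2$ [IM]. It fails for $p>3$ [ADM] and for $0<p<1$ [BM].

**Theorem 6.1.** *Let $1\le p\le3$.*

(i) *On every open subset of $\mathbb R^2$, the functional $E_p$ is lower semicontinuous under locally uniform convergence of eikonal solutions with $BV_{\rm loc}$ gradient.*

(ii) *If $u$ is such a solution on $\mathbb R^2$ and $u=d$ outside $\Omega$, then $E_p(u)\ge E_p(d)$. For $p>1$, equality holds only if $u=d$.*

*Proof.* For $p=3$, part (i) is contained in Theorem 2.4(i). Part (ii) follows from Theorem 2.4(ii) in a large disc, together with Theorem 3.2. We reduce the other exponents to this case by the Lorentz invariance of the eikonal equation.

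*Step 1: a change of variables.* Let $b\in B_1$. Choose coordinates with $b=(\beta,0)$, and put $\gamma=(1-\beta^2)^{-1/2}$. For a solution $u$ on a disc or on the plane, define
$$\Psi(x)=\big(\gamma(x_1-\beta u(x)),\,x_2\big),\qquad \tilde u(\Psi(x))=\gamma\,(u(x)-\beta x_1).$$
The map $\Psi$ is bi-Lipschitz, with constants depending only on $\beta$. Writing $q=\nabla u(x)$, we have
$$\nabla\tilde u(\Psi(x))=\frac{(q_1-\beta,\ q_2/\gamma)}{1-\beta q_1}.$$
So $\tilde u$ is again an eikonal solution with $BV_{\rm loc}$ gradient. At corresponding jump points,
$$|[\nabla\tilde u]|^2=K_b\,|[\nabla u]|^2,\qquad K_b=\frac{1-|b|^2}{(1-b\cdot\nabla u^+)(1-b\cdot\nabla u^-)} .$$
Along the jump set, $\frac12|[\nabla u]|\,d\mathcal H^1$ is the length element $(|dx|^2-du^2)^{1/2}$, which the transformation preserves. Hence
$$E_3(\tilde u)=E^b(u):=\int_{J_{\nabla u}}K_b\,|[\nabla u]|^3\,d\mathcal H^1 .$$

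*Step 2: each $E^b$ satisfies* (i) *and* (ii), *with uniqueness.* Let $u_j\to u$ uniformly on a disc $B$. Every compact subset of $\Psi(B)$ eventually lies in $\Psi_j(B)$, and $\tilde u_j\to\tilde u$ uniformly on it. The case $p=3$ gives lower semicontinuity of $E^b$ on $B$. For a general open set, use disjoint discs covering $\mathcal H^1$-almost all of $J_{\nabla u}$.

For (ii), note that the hypograph of $\tilde d$ is a linear image of that of $d$, so $\tilde d$ is concave. It tends to $-\infty$ at infinity and is $C^1$ outside a compact set. From every point there starts a half-line on which it decreases at unit rate. For very negative $c$, it follows that $\tilde d-c$ is the signed distance function of the bounded convex set $\{\tilde d>c\}$, and that $\tilde u=\tilde d$ outside this set. The case $p=3$ gives $E^b(u)\ge E^b(d)$, with equality only for $u=d$.

*Step 3: averaging.* Write $|b|=2r/(1+r^2)$ with $0<r<1$. Then
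$$\frac{\sqrt{1-|b|^2}}{1-|b|\cos\varphi}=\frac{1-r^2}{1-2r\cos\varphi+r^2}$$
is the Poisson kernel with parameter $r$. By the convolution identity for Poisson kernels, the mean of $K_b$ over the directions of $b$ is
$$\frac{1-r^4}{(1-r^2)^2+r^2|[\nabla u]|^2}.$$
Put $k=(1-r^2)/r$, which ranges over $(0,\infty)$. By Step 2 and Fatou's lemma, the line energy with density $j^3/(k^2+j^2)$, where $j=|[\nabla u]|$, satisfies (i) and (ii), with uniqueness. For $1<p<3$ there is $C_p\in(0,\infty)$ such that
$$j^p=C_p\int_0^\infty\frac{j^3}{k^2+j^2}\,k^{p-2}\,dk ,$$
and integration in $k$ proves the theorem in this range. The case $p=1$ follows by monotone convergence as $k\downarrow0$. ∎
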